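\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Prob}{\mathbf P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ht}{Ht}
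\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}
\title{Rational points of bounded height on homogeneous spaces of semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant and equidistribution, for the smooth projective equivariant compactifications of a large class of homogeneous spaces $G/H$, with $G$ semisimple and $H$ connected. The class is defined by two conditions on the unipotent elements of $H$. The space need not be spherical, $G$ need not be split, $H$ need not be maximal or reductive, and there may be infinitely many rational orbits. For every connected $H$ we obtain an upper bound of the conjectured order.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Manin's conjecture \cite{FMT}, as refined in \cite{Pey1} and \cite{BT}, predicts the number of rational points of bounded anticanonical height $\Ht$ on a Fano variety $X$. For a suitable open subset $U$ it asserts that
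\[
\tag{I.1}\label{e:manin}
\#\{x\in U(\Q)\mid \Ht(x)\le B\}\sim \alpha(X)\,\beta(X)\,\tau\big(X(\A)^{\Br}\big)\;B(\log B)^{r-1}.
\]
Here $r$ is the rank of $\Pic X$, and the constants are recalled in Section \ref{s:notation}. This paper concerns the case in which $X$ is a smooth projective equivariant compactification of $U=G/H$, with $G$ a connected semisimple group over $\Q$ and $H$ a connected subgroup.

For such spaces the formula has been obtained one family at a time. Flag varieties were treated in \cite{FMT}, wonderful compactifications of adjoint groups in \cite{STT} and \cite{GMO}, and compactifications of $H^n/H$ in \cite{GTT}. The result closest to ours is that of Gorodnik and Oh \cite{GO}. They assume that $H$ is semisimple and maximal among connected subgroups, and that $G(\Q_p)$ is transitive on $U(\Q_p)$ for almost all $p$. For a class of heights not restricted to the anticanonical one, they obtain the order of magnitude of the counting function, and an asymptotic formula if $G$ is simply connected. Further cases, for groups of semisimple rank one, are settled in \cite{TT} and \cite{BBDG}.

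Let $R$ be the algebraic subgroup of $H$ generated by its unipotent elements. We prove \eqref{e:manin}, for every smooth projective equivariant compactification and every adelic metric, under the following two conditions.
\begin{enumerate}
\item[(A)] $R$ is contained in no proper normal subgroup of $G$.
\item[(B)] For every parabolic $\Q$-subgroup $P$, the group $R$ has only finitely many fixed points in $(G/P)(\bar\Q)$.
\end{enumerate}
This is Theorem \ref{t:manin}, which also gives the equidistribution of the points. The conditions hold if $H$ is semisimple with finite centralizer, and if $H$ contains a regular unipotent element. If $G$ is almost simple and anisotropic, they hold for every connected $H$ that is not a torus. One example is the component of the Hilbert scheme that parametrizes twisted cubics. We do not prove \eqref{e:manin} when (A) or (B) fails, for instance when $H$ is a torus. In that case we obtain only the upper bound $O(B(\log B)^{r-1})$.

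One step parallels an argument of van den Ban and Kuit \cite[Thm.~6.7, Cor.~7.2, Thm.~A.8]{BK}. They construct $H$-fixed distribution vectors by integrating densities over quotients that carry no invariant measure. An integral that is hard to estimate is tied to an accessible one by Fubini's theorem along a fibration. The identity is first applied to a positive function, and this dominates everything else.

In Section \ref{s:fibration} we do the same with the two fibrations
\[
\tag{I.2}
G(\A)/G(\Q)\;\longleftarrow\; G(\A)/H(\Q)\;\longrightarrow\; G(\A)/H(\A).
\]
Summation along the first counts rational points. On the base of the second, Peyre's measure $\tau$ is a density, and the anticanonical height is exactly the Jacobian in Fubini's theorem. Thus $H$ need not be unimodular, and $H(\A)/H(\Q)$ may have infinite volume. For $H$ without characters the resulting identity is the mass formula of \cite{Weil} and \cite{BR}.

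We count with respect to all heights at once, as proposed in \cite{Pey2}. For $y\in\fa=\Hom(\Pic X,\R)$ let $\nu_y$ be the normalized counting measure that records the points whose multi-height is near $y$. In Section \ref{s:average} we find the limit of its average over $G(\A)/G(\Q)$. By positivity the measures $\nu_y$ themselves are bounded, and we can pass to a limit $\mu$. In Section \ref{s:limits} we use (B) to show that no mass is lost at infinity if $y$ lies deep in the dual of the effective cone.

It remains to show that $\mu$ equals its own average. The use of equidistribution of $H$-orbits for counting goes back to \cite{DRS}, and that of Ratner's theorem to \cite{EMS} and, for rational points, \cite{GO}. The difficulty is to exclude the subgroups between $R$ and $G$, which may come in continuous families. A semisimple one would attach to almost every point of $X(\A)$ an adelic vector in a nontrivial representation of $G$. In Section \ref{s:moves} we show that this is impossible, because a nonconstant regular function on $U$ has a pole and a random point of $X(\A)$ meets each boundary divisor at infinitely many primes. The invariance of $\mu$ follows in Section \ref{s:invariance}, and the asymptotic formula in Section \ref{s:formula}. Section \ref{s:cases} lists special cases and extends the result to number fields. The nondivergence estimate that we need is derived in the appendix.

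\section{Notation and preliminaries}\label{s:notation}

Groups and varieties are defined over $\Q$ unless another field is named, and a bar denotes extension of scalars to $\bar\Q$. Integral models are fixed away from finitely many primes. Let $U=G/H\subseteq X$ be as in the introduction, with base point $x_0$ and dimension $d>0$. The stabilizer of $x\in U$ is denoted by $H_x$, and $R_x$ is the subgroup generated by its unipotent elements. Conditions (A) and (B) are assumed only where this is stated.

It is convenient to enlarge $G$. By \cite[\S3]{CT} it has a central extension by a torus, whose derived group is simply connected and whose abelianization is a product of tori $\Res_{F/\Q}\mathbb G_m$. From now on $G$ denotes such an extension, $G'$ its derived group, and $T=G/G'$. The connected centre $Z$ of $G$ acts trivially on $X$, and $H$ is still connected. The group $R$ lies in $G'$, and (A) is to be read in $G'$. By \cite{CT}, we have $\Pic G=\Pic\bar G=0$, every unramified Brauer class of $G$ is constant, and $G$-torsors satisfy the Hasse principle.

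Let $A_G$ be the identity component of the group of real points of the maximal split torus in $Z$. We put
$$
Y=G(\A)/G(\Q)A_G .
$$
The Tamagawa number of $G$ is $1$, so the Tamagawa measure $dg$ is a probability measure on $Y$.

The variety $\bar X$ is unirational. Hence $\Pic\bar X$ is free of finite rank, and $H^i(X,\mathcal O_X)=0$ for $i>0$. The class $-K_X$ is big by \cite{FZ}. Let $D_1,\dots,D_m$ be the irreducible divisors contained in $X\setminus U$. All units on $\bar U$ are constant, so we have exact sequences
\begin{equation}\label{e:pic}
\begin{gathered}
0\to \textstyle\bigoplus_i\Z D_i\to\Pic X\to\Pic U\to0,\\
0\to X^*(G)\to X^*(H_x)\to\Pic U\to0
\end{gathered}
\end{equation}
for $x\in U(\Q)$, and likewise over $\bar\Q$; see \cite[Prop.~6.10]{San}.

We give $\fa=\Hom(\Pic X,\R)$ the Lebesgue measure $da$ for which $\Hom(\Pic X,\Z)$ has covolume $1$, and put $\kappa(a)=a(-K_X)$. Let $\Lambda\subseteq\fa$ be the cone of elements that are nonnegative on all effective classes. Then
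$$
\alpha(X)=\frac1{(r-1)!}\int_\Lambda e^{-\kappa(a)}\,da,\qquad \beta(X)=|\Br X/\Br\Q| .
$$

Fix an adelic metric on $-K_X$. At a place $v$ it is a positive density on $X(\Q_v)$, and so defines a measure $\tau_v$. For a Galois module $M$ let $L^*(M)$ be the leading coefficient at $s=1$ of the Artin $L$-function of $M\otimes\Q$, and $L_p(M)$ the value there of the local factor. Peyre's measure is the finite measure
\begin{equation}\label{e:tau}
\tau=L^*(\Pic\bar X)\;\tau_\infty\times\prod_p L_p(\Pic\bar X)^{-1}\tau_p
\end{equation}
on the compact space $X(\A)$. The same formula with $\Pic\bar U$ defines a measure $\tau_U$ on the restricted product $U(\A)$.

Extend $-K_X$ to a basis of $\Pic X\otimes\Q$ and choose adelic metrics on the other basis elements. The logarithmic heights combine to a map $h:X(\Q)\to\fa$ with $\Ht=e^{\kappa\circ h}$. Every line bundle has a power with a unique $G/Z$-linearization. For such a power $L$ and a nonzero vector $e$ in its fibre at $x\in X(\Q_v)$, put
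$$
c_v(g,x)(L)=\log\|e\|_v-\log\|ge\|_v\qquad(g\in G(\Q_v)).
$$
For almost all $p$, the cocycle $c_p$ vanishes on $G(\Z_p)$. Hence $c=\sum_vc_v$ is a continuous $\fa$-valued cocycle, and $G(\A)$ acts on
$$
\Omega=\fa\times X(\A)\qquad\text{by}\qquad g\cdot(a,x)=(a+c(g,x),\,gx).
$$
The group $A_G$ acts trivially. On $\Omega$ we define the measures
\begin{gather*}
\mu_0=e^{\kappa(a)}da\otimes\tau,\qquad \mu_*=\beta(X)\,1_{\fa\times X(\A)^{\Br}}\;\mu_0,\\
\nu_y=e^{-\kappa(y)}\sum_{x\in U(\Q)}\delta_{(h(x)-y,\;x)}\qquad(y\in\fa).
\end{gather*}

\begin{lemma}\label{l:basic}
\begin{enumerate}
\item[{\rm(a)}] The measure $\mu_0$ is $G(\A)$-invariant.
\item[{\rm(b)}] Each $\nu_y$ is $G(\Q)$-invariant.
\item[{\rm(c)}] If $L$ is effective, then $h(x)(L)$ is bounded below on $U(\Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The definition of $c_v$ gives $g^*\tau_v=e^{-\kappa(c_v(g,\cdot))}\tau_v$, which implies (a). For $\gamma\in G(\Q)$ we have $h(\gamma x)=h(x)+c(\gamma,x)$, which implies (b). The base locus of an effective $L$ is a proper $G$-stable subvariety. It is therefore disjoint from $U$, and (c) follows.
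\end{proof}

For a $G(\Q)$-invariant measure $\nu$ on $\Omega$ we write $\bar\nu=\int_Y g\nu\,dg$.

\section{A fibration over the adelic points}\label{s:fibration}

We first recall some facts from Galois cohomology. The torsor $G\to U$ gives an exact sequence
\begin{equation}\label{e:brauer}
0=\Pic G\longrightarrow\Pic H\longrightarrow\Br U\longrightarrow\Br G,
\end{equation}
see \cite[Prop.~6.10]{San} and \cite[Thm.~2.8]{BD}. For $\xi\in\Pic H$ and $x\in U(\A)$ we write $\xi(x)=\prod_v\xi_v(x_v)$ for the Brauer--Manin pairing, with values in the roots of unity. Let $\ker^1(H)$ be the finite set of locally trivial classes in $H^1(\Q,H)$.

\begin{lemma}\label{l:cohomology}
\begin{enumerate}
\item[{\rm(a)}] A point $x\in U(\A)$ lies in $G(\A)U(\Q)$ if and only if $\xi(x)=1$ for all $\xi\in\Pic H$.
\item[{\rm(b)}] For $x\in U(\Q)$ the orbit $G(\A)x$ is open in $U(\A)$, and its rational points form $|\ker^1(H)|$ orbits of $G(\Q)$. The Tamagawa number of $H_x$ is $|\Pic H|/|\ker^1(H)|$.
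\item[{\rm(c)}] The elements of $\Pic H$ whose image lies in $\Br X$ represent $\Br X/\Br\Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lang's theorem $G(\Z_p)$ is transitive on $U(\Z_p)$ for almost all $p$. Hence the $G(\A)$-orbit of $x\in U(\A)$ is open, and is determined by the classes of the $x_v$ in $H^1(\Q_v,H)$. By Kottwitz's exact sequence \cite{Kot1}, \cite[Thm.~3.1]{CX}, these classes come from $H^1(\Q,H)$ if and only if $x$ is orthogonal to $\Pic H$. Such a global class is trivial in $H^1(\Q,G)$ by the Hasse principle, so it belongs to a rational point. This proves (a).

The same argument shows that the number of orbits in (b) is $|\ker^1(H_x)|$. The Tamagawa number of $H_x$ is $|\Pic H_x|/|\ker^1(H_x)|$, by \cite[Thm.~10.1]{San} and Weil's conjecture \cite{Kot2}, \cite{Che}. Both orders are unchanged by inner twisting \cite{Kot1}, which gives (b).

A class in $\Br X$ that vanishes at $x_0$ pulls back to an unramified class on $G$ that vanishes at the identity, hence to zero. Now (c) follows from \eqref{e:brauer}.
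\end{proof}

Let $s_i$ be the canonical section of $\mathcal O(D_i)$. Define $\ell:U(\A)\to\R^m$ by $\ell_i(x)=-\sum_v\log\|s_i(x_v)\|_v$. For $a\in\fa$ write $\bar a=(a(D_1),\dots,a(D_m))$. The map $a\mapsto\bar a$ is onto $\R^m$. We denote its fibre over $t$ by $\fa_t$, and give it the measure for which Fubini's theorem holds.

\begin{thm}\label{t:fubini}
For every Borel function $\Phi\ge0$ on $\Omega$ and every $y\in\fa$,
\begin{equation}\label{e:fubini}
\bar\nu_y(\Phi)=\int_{U(\A)}\Big(\sum_{\xi\in\Pic H}\xi(x)\Big)\int_{\fa_{\ell(x)-\bar y}}\Phi(a,x)\,e^{\kappa(a)}\,da\;d\tau_U(x).
\end{equation}
\end{thm}

\begin{proof}
After a translation we may assume that $y=0$. The $G(\Q)$-orbit of $x\in U(\Q)$ contributes
\begin{equation}\label{e:unfold}
\int_{G(\A)/H_x(\Q)A_G}\Phi\big(h(x)+c(g,x),\,gx\big)\,dg
\end{equation}
to the left-hand side. We integrate along the fibres of $g\mapsto gx$.

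Choose left invariant forms of top degree on $G$ and $H_x$, defined over $\Q$. They determine a vector $e\in\wedge^d(\fg/\fh_x)$, the fibre of $-K_X$ at $x$. At $g\in G(\Q_v)$, the quotient of the two densities gives volume $1$ to $ge$, whereas $\tau_v$ gives it volume $\|ge\|_v$. Fubini's theorem for densities therefore reads
$$
\int_{G(\Q_v)}f(g)\,dg=\int_{G(\Q_v)x}\;\int_{H_x(\Q_v)}f(gk)\,\|gke\|_v^{-1}\,dk\;d\tau_v(gx)\qquad(f\ge0).
$$
For $v=\infty$ this is \cite[Thm.~A.8]{BK}. The proof by local trivialization is the same at finite places.

We take the product over $v$. By \eqref{e:pic}, the quotients of the convergence factors of the Tamagawa measures of $G$ and $H_x$ are the factors in $\tau_U$. Moreover,
$$
\prod_v\|g_ve\|_v^{-1}=e^{\kappa(h(x)+c(g,x))}.
$$
Since the $s_i$ are $G$-invariant, $h(x)+c(g,x)$ lies in $\fa_{\ell(gx)}$. Replacing $g$ by $gk$ with $k\in H_x(\A)$ adds $c(k,x)\in\fa_0=\Hom(\Pic U,\R)$ to it.

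By the definition of the Tamagawa number, the image of the measure on $H_x(\A)/H_x(\Q)A_G$ under $k\mapsto c(k,x)$ is that number times the measure on $\fa_0$ induced by the second sequence in \eqref{e:pic}. The first sequence induces the same measure, since for both the covolume of $\Hom(\Pic U,\Z)$ is the inverse of the order of the torsion subgroup of $\Pic U$. Thus \eqref{e:unfold} equals
$$
\frac{|\Pic H|}{|\ker^1(H)|}\int_{G(\A)x}\int_{\fa_{\ell(x')}}\Phi(a,x')\,e^{\kappa(a)}\,da\;d\tau_U(x').
$$
Now sum over the $G(\Q)$-orbits and apply Lemma \ref{l:cohomology} (a) and (b).
\end{proof}

\section{The averaged counting measure}\label{s:average}

Let $L$ be a line bundle on $X$ and $V$ a $\Q$-vector space with a basis. Let $\iota$ be a section of $L\otimes V$ whose zero set is disjoint from $U$ and has codimension at least $2$. We put
$$
e_\iota(x)=-\sum_v\log\|\iota(x_v)\|_v\qquad(x\in U(\A)).
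$$
The local computation in the next proof is of the kind made in \cite{CLT}.

\begin{prop}\label{p:average}
Let $\cK\subseteq\fa$ be compact.
\begin{enumerate}
\item[{\rm(a)}] $\bar\nu_y(\cK\times X(\A))$ is bounded uniformly in $y\in\fa$.
\item[{\rm(b)}] If $y(D_i)\to\infty$ for every $i$, then $\bar\nu_y\to\mu_*$ vaguely.
\item[{\rm(c)}] $\bar\nu_y(\cK\times\{x\in U(\A)\mid e_\iota(x)>N\})\to0$ as $N\to\infty$, uniformly in $y$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\xi\in\Pic H$, a large finite set of places $S$, and a continuous function $\psi$ on $\prod_{v\in S}X(\Q_v)$. Let $\sigma$ be the image of $\psi\,\xi\,\tau_U$ under $(\ell,e_\iota):U(\A)\to\R^{m+1}$. We first factorize $\sigma$.

Let $F_i$ be the algebraic closure of $\Q$ in $\Q(D_i)$. The residue of $\xi$ along $D_i$ is a character of the absolute Galois group of $\Q(D_i)$. If it comes from $F_i$, let $\epsilon_i$ be the corresponding ray class character. Otherwise put $\epsilon_i(\fn)=0$ for every ideal $\fn\ne(1)$ of $F_i$, and $\epsilon_i((1))=1$. With $b_1,\dots,b_{m+1}$ the standard basis of $\R^{m+1}$, define
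$$
\sigma_i=\sum_{\fn\text{ prime to }S}\frac{\epsilon_i(\fn)}{N\fn}\;\delta_{b_i\log N\fn}\qquad(1\le i\le m).
$$
By the asymptotic formula for the number of ideals in a ray class, $|\sigma_i|$ is uniformly bounded on unit intervals of $\R b_i$. For the same reason its translate by $-tb_i$ converges vaguely as $t\to\infty$. The limit is $\operatorname{res}_{s=1}\zeta^S_{F_i}(s)$ times Lebesgue measure if $\epsilon_i=1$, and is zero otherwise.

For $p\notin S$ let $\sigma^{(p)}$ be the image of $L_p(\Pic\bar U)^{-1}\xi_p\tau_p$ under the $p$-component of $(\ell,e_\iota)$. Choose small dense open sets $D_i^\circ\subseteq D_i$ and divide $X(\Z_p)$ into three parts.

On $U(\Z_p)$ we have $\xi_p=1$, and the $p$-component of $(\ell,e_\iota)$ is zero. Since $|U(\F_p)|=|G(\F_p)|/|H(\F_p)|$, this part contributes $(1+O(p^{-2}))\delta_0$.

Next consider the points that meet $D_i^\circ$ transversally modulo $p$. There the $p$-component of $(\ell,e_\iota)$ is $b_i\log p$, and $\xi_p$ is the value of the residue on the Frobenius element of the reduction \cite[\S2.4]{Har}. The geometrically irreducible components of $D_i^\circ$ modulo $p$ correspond to the primes $\fp\mid p$ of degree one in $F_i$. By the Lang--Weil estimate, the component of $\fp$ contributes mass $\epsilon_i(\fp)p^{-1}+O(p^{-3/2})$.

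The remaining points have measure $O(p^{-2})$. It follows that the convolution of $\sigma^{(p)}$ with all the measures
$$
\delta_0-\epsilon_i(\fp)\,N\fp^{-1}\,\delta_{b_i\log N\fp}\qquad(1\le i\le m,\ \fp\mid p\text{ in }F_i)
$$
is $\delta_0+O(p^{-3/2})$ in total variation. These convolutions have a convergent convolution product over $p\notin S$. Including the places of $S$, we obtain
\begin{equation}\label{e:factor}
\sigma=\sigma_1*\dots*\sigma_m*\rho
\end{equation}
with $\rho$ of finite total variation. The passage from finitely many primes to all primes is justified by monotone convergence when $\xi=1$ and $\psi=1$, and then by dominated convergence in general.

For $\varphi\in C_c(\fa)$ put $\tilde\varphi(t)=\int_{\fa_t}\varphi\,e^\kappa$, so that $\tilde\varphi\in C_c(\R^m)$. The term of $\xi$ in \eqref{e:fubini} for $\Phi=\varphi\otimes\psi$ is
$$
\int_{\R^m\times\R}\Big[\int_{\R^m}\tilde\varphi(t+t'-\bar y)\;d(\sigma_1*\dots*\sigma_m)(t)\Big]\,d\rho(t',s).
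$$
The inner integral is bounded uniformly in $t'$ and $y$. Since $\sum_\xi\xi\le|\Pic H|$, the case $\xi=1$, $\psi=1$ proves (a). It also bounds the quantity in (c) by a multiple of $|\rho|\{s>N\}$, which proves (c).

For (b) we apply dominated convergence. The limit is zero unless all $\epsilon_i$ equal $1$, which by purity means that $\xi\in\Br X$. In that case the total mass of $\rho$, multiplied by the residues of the $\zeta_{F_i}^S$, is $\int\psi\,\xi\,d\tau$. Indeed, $L(s,\Pic\bar X)=L(s,\Pic\bar U)\prod_i\zeta_{F_i}(s)$. The limit is therefore $\int\varphi\,e^\kappa\,da\int\psi\,\xi\,d\tau$. By Lemma \ref{l:cohomology} (c), the sum over $\xi$ is $\mu_*(\varphi\otimes\psi)$. In view of (a), these test functions suffice.
\end{proof}

\begin{cor}\label{c:bounded}
For every $\Phi\in C_c(\Omega)$, the number $\nu_y(\Phi)$ is bounded uniformly in $y\in\fa$.
\end{cor}

\begin{proof}
Choose $\Phi_1\in C_c(\Omega)$ with $\Phi_1(g\omega)\ge|\Phi(\omega)|$ for all $\omega$ and all $g$ in a compact neighbourhood of $1$. Then $\nu_y(|\Phi|)\ll\bar\nu_y(\Phi_1)$.
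\end{proof}

\section{Limits of counting measures}\label{s:limits}

In this section we assume (B). We write $y\to\infty$ in $\Lambda$ if $y\in\Lambda$ and the distance from $y$ to the boundary of $\Lambda$ tends to infinity. Then $y(L)\to\infty$ for every nonzero effective class $L$. For a prime $p$ we consider the open $G(\A)$-invariant set
$$
\Omega_p=\{(a,x)\in\Omega\mid x_p\in G(\Q_p)x_0\}.
$$

\begin{prop}\label{p:escape}
Let $H$ be split over $\Q_p$ and let $\eps>0$. There is a compact set $C_{p,\eps}\subseteq Y$ such that for all nonnegative $\Phi\in C_c(\Omega_p)$,
$$
\limsup_{y\to\infty\text{ in }\Lambda}\;\int_{Y\setminus C_{p,\eps}}(g\nu_y)(\Phi)\,dg\le\eps\,\mu_*(\Phi).
$$
\end{prop}

\begin{proof}
For a proper parabolic subgroup $P$, let $w_P\in\wedge\fg'$ span the top exterior power of the Lie algebra of its unipotent radical. Let $x\in U(\Q)$ and let $P\supseteq R_x$ be a proper parabolic $\Q$-subgroup. The connected group $H_x$ preserves the finite set of fixed points of $R_x$ in $G/P$. Hence $P\supseteq H_x$, and $P=\pi(x)$ for an equivariant $\Q$-morphism $\pi$ from $U$ to the variety of conjugates of $P$. By (B), only finitely many maps $\pi$ arise as $x$ and $P$ vary.

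The rational map $x\mapsto[w_{\pi(x)}]$ on $X$ is given by a section $\iota$ of $L\otimes\wedge\fg'$ as in Section \ref{s:average}. Here $L$ is effective and nontrivial, because $\pi$ is not constant. Regard $\iota$ as an equivariant map from $L^{-1}$ to the trivial bundle. With $\|\cdot\|$ the product of the local norms, we find
\begin{equation}\label{e:flagheight}
\log\|g\,w_{\pi(x)}\|=\big(h(x)+c(g,x)\big)(L)-e_\iota(gx).
\end{equation}

Call $(g,x)\in G(\A)\times U(\Q)$ exceptional if $\|g\,w_{\pi(x)}\|<1$ for some $\pi$. If moreover $g\cdot(h(x)-y,x)$ lies in the support of $\Phi$, then \eqref{e:flagheight} gives $e_\iota(gx)\ge y(L)-O(1)$. By Proposition \ref{p:average} (c), the exceptional pairs contribute $o(1)$ to $\bar\nu_y(\Phi)$.

For the other pairs we unfold as in \eqref{e:unfold} and integrate first over $R_x(\A)/R_x(\Q)$. Neither the value of $\Phi$ nor the property of being exceptional changes along these fibres. By Proposition \ref{p:nondiv}, each fibre spends a proportion at most $\eps$ outside a compact set that depends only on $p$ and $\eps$. These pairs therefore contribute at most $\eps\bar\nu_y(\Phi)$, which tends to $\eps\mu_*(\Phi)$.
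\end{proof}

Let $\mu$ be a vague limit of $\nu_y$ along a sequence $y\to\infty$ in $\Lambda$. It is a $G(\Q)$-invariant Radon measure.

\begin{cor}\label{c:disintegration}
\begin{enumerate}
\item[{\rm(a)}] $\bar\mu=\mu_*$.
\item[{\rm(b)}] There is a Borel family $(m_\omega)_{\omega\in\Omega}$ of measures on $Y$, of mass $1$ on an invariant $\mu_*$-conull set and zero elsewhere, such that $m_{g\omega}=g\,m_\omega$ for all $g\in G(\A)$ and $\omega\in\Omega$, and
\begin{equation}\label{e:disint}
\int_Y f(g)\,(g\mu)(\Phi)\,dg=\int_\Omega\Phi(\omega)\,m_\omega(f)\,d\mu_*(\omega)
\end{equation}
for all $\Phi\in C_c(\Omega)$ and all bounded Borel functions $f$ on $Y$.
\item[{\rm(c)}] Let $H$ be split over $\Q_p$. For almost all $\omega\in\Omega_p$ we have $(g\,m_\omega)(Y\setminus C_{p,\eps})\le\eps$ for all $g\in G(\A)$ and all rational $\eps>0$.
\end{enumerate}
\end{cor}

\begin{proof}
The functions $g\mapsto(g\nu_y)(\Phi)$ converge pointwise to $(g\mu)(\Phi)$, and by Corollary \ref{c:bounded} they are locally uniformly bounded. Fatou's lemma gives $\bar\mu\le\mu_*$. Proposition \ref{p:escape} gives equality on $\Omega_p$ whenever $H$ splits over $\Q_p$. There are infinitely many such $p$, and the complement of $U(\Z_p)$ has measure $O(1/p)$. Hence these sets cover $\Omega$ up to a $\mu_*$-null set, and (a) follows.

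The image of $dg\otimes\mu$ under $(g,\omega)\mapsto(g\omega,g)$ defines a measure on $\Omega\times Y$. It is invariant under the diagonal action of $G(\A)$, and its projection to $\Omega$ is $\mu_*$. Let $m_\omega$ be its conditional measures. They are equivariant almost everywhere, and by \cite[Prop.~B.5]{Zim} they can be chosen strictly equivariant on an invariant conull set. This gives (b).

By Proposition \ref{p:escape} and \eqref{e:disint}, we have $m_\omega(Y\setminus C_{p,\eps})\le\eps$ almost everywhere on $\Omega_p$. For almost every $\omega$, the inequality in (c) thus holds for almost every $g$. Its left-hand side is lower semicontinuous in $g$, so it holds for all $g$.
\end{proof}

\section{Translations towards the boundary}\label{s:moves}

Conditions (A) and (B) play no role in this section. Let $E$ be a finite Galois extension of $\Q$ over which $G$ and $H$ split. Let $\cP$ be the set of primes $\fp$ of $E$ with $E_\fp=\Q_p$, from which finitely many may be omitted. Through $\fp$, objects defined over $E$ are regarded as defined over $\Q_p$. A vector in a lattice $V(\Z_p)$ is called primitive if it is not divisible by $p$.

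\begin{lemma}\label{l:moves}
If $E$ is large enough, there are a finite set $J=J_0\sqcup J_1$, elements $a_j\in\fa$ and $\eta_j\in X_*(\bar T)$, and sets $B_{j,\fp}\subseteq U(\Q_p)$ for $j\in J$, $\fp\in\cP$, with the following properties.
\begin{enumerate}
\item[{\rm(a)}] Every point of $B_{j,\fp}$ has the form $gx_0$, where $g\in G(\Q_p)$ satisfies $c_p(g,x_0)=a_j\log p$ and has image in $\eta_j(p)T(\Z_p)$.
\item[{\rm(b)}] $\tau_p(B_{j,\fp})\asymp1$ for $j\in J_0$, and $\tau_p(B_{j,\fp})\asymp1/p$ for $j\in J_1$.
\item[{\rm(c)}] The $a_j$ span $\fa$, and the $\eta_j$ generate $X_*(\bar T)$.
\item[{\rm(d)}] Let $V$ be a representation of $G$ with $V^G=0$. For almost all $\fp\in\cP$ and every primitive $z\in V^H(\Z_p)$, the set of points $gx_0\in\bigcup_{j\in J_1}B_{j,\fp}$ with $gz\notin V(\Z_p)$ has measure $\gg1/p$, uniformly in $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J_0$ be a basis of the cocharacters of a split maximal torus of $H_E$. For $j\in J_0$ put $B_{j,\fp}=U(\Z_p)$ and take $g\in G(\Z_p)j(p)$. Then (a) holds, with $\eta_j$ the image of $j$ and $a_j(L)$ the weight of $j$ on the fibre of $L$ at $x_0$.

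Let $J_1$ be the set of irreducible divisors $D\subseteq\bar X\setminus\bar U$. The fraction field of the strict henselization of $\bar X$ at the generic point of $D$ has cohomological dimension $1$. Since $H$ is connected, the torsor $G\to U$ has a point over this field, by Steinberg's theorem \cite{Ste}. Hence there is an \'etale map $X'\to\bar X$ with $X'$ affine, such that the preimage of $\bar X\setminus\bar U$ is a smooth irreducible divisor $D'=\{t=0\}$ dominating $D$, and such that $X'\setminus D'\to\bar U$ lifts to a morphism
$$
s:X'\setminus D'\to\bar G.
$$
Enlarge $E$ so that all this is defined over $E$. Let $B_{D,\fp}$ be the image of $\{x'\in X'(\Z_p)\mid|t(x')|_p=1/p\}$, and take $g=s(x')$. For a character $\chi$ of $T$, let $\langle\chi,\eta_D\rangle$ be the order of $\chi\circ s$ along $D'$. For a linearized bundle $L$ and a nonzero vector $e$ in its fibre at $x_0$, let $a_D(L)$ be the order along $D'$ of the section $s\cdot e$. Both $\chi\circ s$ and $s\cdot e$ are invertible off $D'$, so (a) holds. The Lang--Weil estimate gives (b).

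A class in $\Pic X\otimes\R$ killed by the $a_j$ with $j\in J_0$ restricts to zero on $U$. It is therefore a combination of the $D_i$. Since $a_D(D_i)$ is $1$ if $D\subseteq\bar D_i$ and $0$ otherwise, the $a_j$ span $\fa$.

Next let $n$ be a prime and $\chi$ a character of $\bar T$ with $n\mid\langle\chi,\eta_j\rangle$ for all $j$. To complete (c), we must show that $\chi$ is an $n$-th power. The conditions for $J_0$ give $\chi|_{\bar H}=\chi_1^n$ for a character $\chi_1$ of $\bar H$. Let $M$ be the homogeneous line bundle on $\bar U$ defined by $\chi_1$, and let $e$ span its fibre at $x_0$. Then
$$
gx_0\longmapsto\chi(g)^{-1}(ge)^{\otimes n}
$$
trivializes $M^n$. Extend $M$ to $\bar X$. By the conditions for $J_1$, the order of this section along every boundary divisor is divisible by $n$. We can thus choose the extension so that the section trivializes $M^n$ on $\bar X$. As $\Pic\bar X$ is torsion free, it is the $n$-th power of a trivialization of $M$. So $\chi$ is the $n$-th power of a unit on $\bar G$, and hence of a character.

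We turn to (d). For nonzero $z\in V^H$, the map $f_z(gx_0)=gz$ is regular and nonconstant on $U$. It therefore has a pole along some $D\in J_1$. Let $k$ bound the orders of these poles. The linear map sending $z$ to the polar parts of $f_z$ along the divisors $D'$ is injective, and remains so modulo almost all $\fp$.

Thus for primitive $z$ the reduction of $f_z$ has a pole along some $D'$. Its leading coefficient has bounded degree, so it vanishes at only $O(p^{d-2})$ points of $D'(\F_p)$. On the residue disc of any other point, complete $t$ to a system of coordinates and fix the other coordinates. Then
$$
f_z=\sum_{i\ge-k}z_it^i,\qquad z_i\in V(\Z_p),
$$
and $z_i$ is primitive for some $i<0$. Put $t=pu$. The terms for which $\|z_ip^i\|$ is largest have norm at least $p$, and after scaling they reduce to a nonzero Laurent polynomial in $u$. Hence $f_z\notin V(\Z_p)$ for all units $u$ outside at most $k$ residue classes. This proves (d).
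\end{proof}

Let $\Prob$ be the probability measure on $X(\A)$ proportional to $\tau$. It is a product measure. The following lemma is the usual second moment argument of Tur\'an.

\begin{lemma}\label{l:turan}
Let $B_n\subseteq X(\A)$ be events of positive probability that depend on disjoint sets of places, with $\sum_n\Prob(B_n)=\infty$. For every bounded Borel function $F\ge0$,
$$
\liminf_{n\to\infty}\frac1{\Prob(B_n)}\int_{B_n}F\,d\Prob\le\int F\,d\Prob .
$$
\end{lemma}

\begin{proof}
By independence, $\sum_{n\le N}1_{B_n}\big/\sum_{n\le N}\Prob(B_n)$ tends to $1$ in $L^2(\Prob)$. Integrate against $F$.
\end{proof}

The next proof exchanges two primes of comparable size. This device is familiar from the computation of the type of adelic actions, see \cite{BZ}.

\begin{prop}\label{p:eigen}
Let $\chi$ be a unitary character of $T(\A)$ that is trivial on $T(\Q)$ and on the image of $A_G$. Let $f$ be a bounded Borel function on $\Omega$ such that $f(g\omega)=\chi(g)f(\omega)$ for all $g\in G(\Q_p)$, for almost all $p$.
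\begin{enumerate}
\item[{\rm(a)}] If $\chi=1$, then $f$ is independent of $a\in\fa$, up to a $\mu_0$-null set.
\item[{\rm(b)}] If $f$ is not zero almost everywhere, then $\chi\circ N_{E/\Q}=1$ on $T(\A_E)$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $j\in J$ and let $\theta=\chi\circ N_{E/\Q}\circ\eta_j$, a Hecke character of $E$. We claim that for every idele $u$ of $E$,
\begin{equation}\label{e:shift}
f(a-a_j\log|u|,\,x)=\theta(u)\,f(a,x)\quad\text{almost everywhere}.
\end{equation}

Let $\fp,\fp'\in\cP$ lie over large distinct primes $p,p'$. Let
$$
b\in B_{j,\fp}\times U(\Z_{p'}),\qquad b'\in U(\Z_p)\times B_{j,\fp'},
$$
and write $x^*$ for the coordinates at the other places. By Lemma \ref{l:moves} (a),
\begin{align*}
f(a+a_j\log p,\,b,\,x^*)&=\theta(\fp)\,f(a,(x_0,x_0),x^*),\\
f(a+a_j\log p',\,b',\,x^*)&=\theta(\fp')\,f(a,(x_0,x_0),x^*).
\end{align*}
Consequently,
\begin{equation}\label{e:swap}
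f\big(a+a_j\log(p'/p),\,b',\,x^*\big)=\theta(\fp')\theta(\fp)^{-1}f(a,b,x^*).
\end{equation}

Fix a large compact set $\cK\subseteq\fa$ and $\eps>0$. Choose a bounded continuous function $f_0$, depending on $a$ and finitely many places, such that $F(x)=\int_\cK|f-f_0|(a,x)\,da$ has mean less than $\eps$.

By Hecke's prime number theorem, the points $(\theta(\fp),\log p)$ are equidistributed in the image of $(\theta,-\log|\cdot|)$, with density proportional to $e^t/t$ in the second coordinate $t$. Hence, for any $\delta>0$, there is a sequence of pairs $(\fp_n,\fp_n')$, over distinct rational primes, such that $\sum1/p_n=\infty$ and
$$
\big|\theta(\fp_n')\theta(\fp_n)^{-1}-\theta(u)\big|<\delta,\qquad\big|\log(p_n'/p_n)+\log|u|\big|<\delta .
$$

Apply Lemma \ref{l:turan} to the union of the two sets in which $b$ and $b'$ vary. These sets have comparable probabilities. So for some large $n$ there are $b$ and $b'$ for which both $f(\cdot,b,\cdot)$ and $f(\cdot,b',\cdot)$ are within $O(\eps)$ of $f_0$, in the $L^1$-norm over $\cK$ and $x^*$. Insert this in \eqref{e:swap} and take $\delta$ small in terms of $f_0$. We find that $f_0$, and hence $f$, satisfies \eqref{e:shift} up to $O(\eps)$ in $L^1$ over any compact set well inside $\cK$. This proves the claim.

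Since the $a_j$ span $\fa$, assertion (a) follows. In the situation of (b), the claim shows that $\theta$ is trivial on the ideles of norm one. It is also trivial on the positive reals, embedded diagonally at infinity, because $N_{E/\Q}\circ\eta_j$ maps them into the image of $A_G$. Thus $\theta=1$ for every $j$. Since the $\eta_j$ generate $X_*(\bar T)$, we obtain (b).
\end{proof}

\begin{prop}\label{p:novector}
Let $V$ be a representation of $G$ with $V^G=0$. Let $(n_\omega)_{\omega\in\Omega}$ be a Borel family of measures on $V(\A)$ of mass at most $1$, with $n_{g\omega}=g\,n_\omega$ for all $g\in G(\A)$. Assume that each $n_\omega$ is carried by the vectors that are primitive at almost all primes. Then $n_\omega=0$ for $\mu_0$-almost all $\omega$.
\end{prop}

\begin{proof}
Apply Proposition \ref{p:eigen} (a) to $\omega\mapsto n_\omega(\psi)$, for a countable separating family of functions $\psi$ that depend on finitely many places. We see that for almost all $x$, the map $a\mapsto n_{(a,x)}$ is almost everywhere equal to a constant $n_x$. The set of such $x$ is invariant. Putting $n_x=0$ elsewhere, we have $n_{gx}=g\,n_x$ for all $g$ and $x$.

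Suppose that $M=\int n_x(V(\A))\,d\Prob(x)$ is positive, and let $\eps>0$. For a large finite set $S$, the function
$$
F(x)=n_x\{z\mid z_p\text{ is not primitive for some }p\notin S\}
$$
has mean less than $\eps$.

Let $\fp\in\cP$ be large. Let $n^p$ be the average of $n_x$ over all coordinates other than $x_p$, with $x_p=x_0$ fixed. This finite measure is $H(\Q_p)$-invariant. The group $H$ is split over $\Q_p$. So a vector of $V(\Q_p)$ that is not fixed by $H$ is sent to infinity by one of finitely many unipotent or split one-parameter subgroups. It follows that $z_p\in V^H$ for $n^p$-almost all $z$. Moreover, $U(\Z_p)=G(\Z_p)x_0$ has probability $1-O(1/p)$, whence
$$
n^p\{z\mid z_p\in V^H(\Z_p)\text{ is primitive}\}\ge M-2\eps .
$$
For small $\eps$ this shows that $V^H\ne0$, so that $J_1$ is not empty.

Let $B_\fp$ be the event $x_p\in\bigcup_{j\in J_1}B_{j,\fp}$. If $x_p=gx_0$ is fixed, then the average of $n_x$ over the other coordinates is $g\,n^p$. By Lemma \ref{l:moves} (b) and (d),
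$$
\frac1{\Prob(B_\fp)}\int_{B_\fp}F\,d\Prob\ge c_0\,(M-2\eps),
$$
with $c_0>0$ independent of $\eps$ and $\fp$. Choose one $\fp$ above each prime that splits in $E$. Then $\sum\Prob(B_\fp)=\infty$, and Lemma \ref{l:turan} gives $c_0(M-2\eps)\le\eps$. This is false for small $\eps$.
\end{proof}

\section{Invariance of the limit}\label{s:invariance}

We now assume (A) and (B), and keep the measures $\mu$ and $m_\omega$ of Section \ref{s:limits}. By the Hasse principle for $G'$, the quotient $G'(\A)\backslash Y$ is an open subgroup of the compact group $T(\A)/T(\Q)A_G$.

We use the measure classification of Ratner \cite{Rat} and of Margulis and Tomanov \cite{MT}, in the arithmetic form of \cite[Thm.~2]{Tom}. Let $S=\{\infty,p\}$, let $\Gamma\subseteq G'(\Q)$ be $S$-arithmetic, and let $W\subseteq G'(\Q_p)$ be generated by one-parameter unipotent subgroups. Then every $W$-invariant ergodic probability measure on $G'(\Q_S)/\Gamma$ is the translate, by some $g$, of the invariant measure on a closed orbit $Q_1\Gamma/\Gamma$. Here $Q_1$ has finite index in $Q(\Q_S)$ for a connected $\Q$-subgroup $Q\subseteq G'$, and $g^{-1}Wg\subseteq Q_1$.

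\begin{lemma}\label{l:ratner}
Let $G$ be split over $\Q_p$, let $W$ be as above, and let $\sigma$ be a $W$-invariant probability measure on $Y$. Suppose that for $\sigma$-almost all $g$, the group $g_p^{-1}Wg_p$ lies in no proper $\Q$-subgroup of $G'$. Then $\sigma$ is $G'(\A)$-invariant.
\end{lemma}

\begin{proof}
Disintegrating over $G'(\A)\backslash Y$ and translating, we may assume that $\sigma$ lives on $G'(\A)/G'(\Q)$. Let $K$ be a compact open subgroup of the adelic points of $G'$ away from $S$. By strong approximation, $K\backslash G'(\A)/G'(\Q)=G'(\Q_S)/\Gamma$ for an $S$-arithmetic group $\Gamma$. By hypothesis, $Q=G'$ for almost all ergodic components of the image of $\sigma$. The group $G'(\R)$ is connected and $G'(\Q_p)$ is generated by unipotent elements, so $Q_1=G'(\Q_S)$. Thus the image of $\sigma$ is the invariant measure, for every $K$.
\end{proof}

\begin{prop}\label{p:derived}
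The measure $m_\omega$ is $G'(\A)$-invariant for almost all $\omega$.
\end{prop}

\begin{proof}
It suffices to consider $\omega=(a,x)\in\Omega_p$, for a prime $p$ over which $G$ and $H$ split. Let $W_\omega$ be generated by the one-parameter unipotent subgroups of $H_{x_p}(\Q_p)$. It is Zariski dense in $R_{x_p}$. It fixes $\omega$, and hence $m_\omega$.

For $g\in G(\A)$ let $Q(\omega,g)$ be the smallest $\Q$-subgroup of $G'$ containing $g_p^{-1}W_\omega g_p$. By minimality it is generated by unipotent elements. It is unchanged by the diagonal action of $G(\A)$, and $Q(\omega,g\gamma)=\gamma^{-1}Q(\omega,g)\gamma$ for $\gamma\in G(\Q)$. By Lemma \ref{l:ratner}, we must show that $Q(\omega,g)=G'$ for $m_\omega$-almost all $g$.

First consider the $g$ for which $Q(\omega,g)$ has a nontrivial unipotent radical. By the theorem of Borel and Tits, this group lies in a proper parabolic $\Q$-subgroup $P$. Then $g_pPg_p^{-1}$ contains $R_{x_p}$, and by (B) it is one of finitely many subgroups determined by $\omega$. Suppose that one of these, say $P_1$, occurs on a set of $m_\omega$-measure $\delta>0$. Choose $t\in P_1(\Q_p)$ that contracts $w_{P_1}$. For $g$ in that set, $\|t^ng\,w_P\|\to0$, so $t^ng$ leaves every compact subset of $Y$. Hence
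$$
\liminf_{n\to\infty}\;(t^nm_\omega)(Y\setminus C)\ge\delta
$$
for every compact $C$. By Corollary \ref{c:disintegration} (c), this happens only for a null set of $\omega$.

Next consider the $g$ for which $Q=Q(\omega,g)$ is semisimple and different from $G'$. By (A) it is not normal. Let $V$ be the $G$-stable complement of the invariants in $\operatorname{End}(\fg')$. Let $z_Q\in V(\Q)$ be the component in $V$ of the projection onto the Lie algebra of $Q$, orthogonal for the Killing form. Then $z_Q\ne0$. The vector $g\,z_{Q(\omega,g)}\in V(\A)$ is primitive at almost all primes, and depends only on $\omega$ and the image of $g$ in $Y$. Let $n_\omega$ be its distribution under the restriction of $m_\omega$ to the $g$ under consideration, and put $n_\omega=0$ off $\Omega_p$. This family is equivariant, so it vanishes almost everywhere by Proposition \ref{p:novector}.
\end{proof}

\begin{cor}\label{c:limit}
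$\mu=\mu_*$.
\end{cor}

\begin{proof}
Let $\Phi\in C_c(\Omega)$. By Proposition \ref{p:derived} and \eqref{e:disint}, the continuous function $g\mapsto(g\mu)(\Phi)$ descends to the compact abelian group $G'(\A)\backslash Y$. Its integral against a character $\chi$ is $\int\Phi(\omega)\,m_\omega(\chi)\,d\mu_*(\omega)$. Proposition \ref{p:eigen} (b) applies to $\omega\mapsto m_\omega(\chi)$, and shows that this integral is zero unless $\chi\circ N_{E/\Q}=1$.

Let $G_1$ be the fibre product of $G\to T$ and the norm map $\Res_{E/\Q}T_E\to T$. We have just shown that $\mu$ is $G_1(\A)$-invariant. The kernel of $G_1\to G$ is a central torus, the derived group of $G_1$ is $G'$, and its abelianization is a power of $\Res_{E/\Q}\mathbb G_m$. Thus $G_1$ is another admissible choice of the extension in Section \ref{s:notation}. The measures $\nu_y$ and $\mu_*$ do not depend on that choice. Corollary \ref{c:disintegration} (a) for $G_1$ says that the average of $\mu$ over $G_1(\A)/G_1(\Q)A_{G_1}$ is $\mu_*$. This average is $\mu$.
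\end{proof}

\section{The asymptotic formula}\label{s:formula}

Corollaries \ref{c:bounded} and \ref{c:limit} together give the distribution of the points with respect to all heights.

\begin{thm}\label{t:multi}
Assume {\rm(A)} and {\rm(B)}. Then $\nu_y\to\mu_*$ vaguely as $y\to\infty$ in $\Lambda$.
\end{thm}

In the next statement $G$ is again the semisimple group of the introduction.

\begin{thm}\label{t:manin}
Let $G$ be a connected semisimple $\Q$-group and $H$ a proper connected subgroup. Let $X$ be a smooth projective equivariant compactification of $U=G/H$, with the height $\Ht$ of an adelic metric on $-K_X$.
\begin{enumerate}
\item[{\rm(a)}] The number of $x\in U(\Q)$ with $\Ht(x)\le B$ is $O(B(\log B)^{r-1})$ for $B\ge2$.
\item[{\rm(b)}] If {\rm(A)} and {\rm(B)} hold, then for every continuous function $\psi$ on $X(\A)$,
$$
\lim_{B\to\infty}\frac1{B(\log B)^{r-1}}\sum_{\substack{x\in U(\Q)\\ \Ht(x)\le B}}\psi(x)=\alpha(X)\,\beta(X)\int_{X(\A)^{\Br}}\psi\,d\tau .
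$$
In particular, \eqref{e:manin} holds.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $\psi\ge0$. Denote the sum in (b) by $N(B)$. Let $\varphi\in C_c(\fa)$ be nonnegative, with integral $1$ and support in $\{|\kappa|\le\delta\}$. Put
$$
I(B)=\int_{\kappa(y)\le\log B}e^{\kappa(y)}\,\nu_y(\varphi\otimes\psi)\,dy .
$$
The definition of $\nu_y$ gives $N(e^{-\delta}B)\le I(B)\le N(e^\delta B)$.

Since $-K_X$ is big, it is interior to the cone spanned by finitely many effective classes. By Lemma \ref{l:basic} (c), these classes are bounded below on the set of $y$ with $\nu_y(\varphi\otimes\psi)\ne0$. Hence the region $\kappa(y)\le1$ contributes $O(1)$ to $I(B)$. The rest equals
$$
\int_1^{\log B}e^t\,t^{r-1}\int_{\kappa(y)=1}\nu_{ty}(\varphi\otimes\psi)\,dy\;dt,
$$
where $y$ may be restricted to a compact set independent of $t$. Corollary \ref{c:bounded} now gives (a).

Assume (A) and (B), and let $t\to\infty$. If $y$ is interior to $\Lambda$, then $\nu_{ty}(\varphi\otimes\psi)\to\mu_*(\varphi\otimes\psi)$ by Theorem \ref{t:multi}. If $y\notin\Lambda$, then $y(L)<0$ for an effective $L$, so $\nu_{ty}(\varphi\otimes\psi)=0$ for large $t$. The slice $\Lambda\cap\{\kappa=1\}$ has volume $\alpha(X)$. By dominated convergence,
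$$
\frac{I(B)}{B(\log B)^{r-1}}\longrightarrow\alpha(X)\,\beta(X)\int_\fa\varphi\,e^\kappa\,da\int_{X(\A)^{\Br}}\psi\,d\tau .
$$
Letting $\delta\to0$, we obtain (b).
\end{proof}

\section{Some special cases}\label{s:cases}

\begin{cor}
The conclusion of Theorem {\rm\ref{t:manin} (b)} holds in each of the following cases.
\begin{enumerate}
\item[{\rm(a)}] $H$ is reductive, and the centralizer in $G$ of its derived group has a torus, possibly trivial, as identity component.
\item[{\rm(b)}] $H(\bar\Q)$ contains a regular unipotent element of $G$.
\item[{\rm(c)}] $G$ is almost $\Q$-simple and anisotropic, and $H$ is not a torus.
\end{enumerate}
\end{cor}

\begin{proof}
In case (a), $R$ is the derived group of $H$. Let $C$ be its connected centralizer. If $R$ lay in a proper normal subgroup, then $C$ would contain a simple factor of $G$. So (A) holds. The fixed locus of $R$ in $G/P$ is smooth, and its tangent space at a point is the image of $\fg^R$. Hence the $C$-orbits in it are open, so closed, so complete. As $C$ is a torus they are points, and (B) holds.

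A regular unipotent element lies in no proper normal subgroup, and in exactly one parabolic subgroup of each type. This settles (b). In case (c), the group $R$ is nontrivial and connected, and $G$ has no proper parabolic $\Q$-subgroup.
\end{proof}

Case (a) applies to $\PGL(V)/H$ for every semisimple subgroup $H$ that acts irreducibly on $\mathbb P(V)$. For instance, it applies to all smooth projective equivariant compactifications of the space $\PGL_{n+1}/\PGL_2$ of rational normal curves. For $n=3$ one of these is the closure of the twisted cubics in the Hilbert scheme, which is smooth by \cite{PS}. It has dimension $12$, so it is not spherical, and the stabilizer is not maximal.

\begin{rem}
Let $G$, $H$ and $X$ be defined over a number field $F$, and suppose that (A) and (B) hold with $F$ in place of $\Q$. Then they hold for the Weil restrictions to $\Q$. By \cite{Lou}, Weil restriction preserves the anticanonical height, the rank of the Picard group and Peyre's constant. Hence \eqref{e:manin} holds over $F$ as well.
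\end{rem}

\section*{Appendix: Nondivergence of orbits}
\addcontentsline{toc}{section}{Appendix: Nondivergence of orbits}
\setcounter{section}{1}
\setcounter{thm}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{\Alph{section}}

We derive an adelic form of a theorem of Dani and Margulis \cite{DM}; see also \cite[\S7]{GO}. The use of the instability flag for this kind of purpose occurs in \cite{Yang}. The notation is that of Sections \ref{s:notation} and \ref{s:limits}.

\begin{lemma}\label{l:kempf}
There is $\rho\in(0,1)$ with the following property. If $w\in\wedge\fg'$ is rational and nonzero, $g\in G(\A)$ and $\|gw\|<\rho$, then $\|g\,w_P\|<1$ for a proper parabolic $\Q$-subgroup $P$ that contains the stabilizer of $w$.
\end{lemma}

\begin{proof}
We may replace $G$ by its adjoint group. Put $V=\wedge\fg'$. If $w$ is semistable, then one of finitely many homogeneous invariants $f$ has $f(w)\in\Q^\times$. The product formula gives $1=|f(gw)|_\A\ll\|gw\|^{\deg f}$, which is impossible for small $\rho$.

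So $w$ is unstable. By \cite{Kem} it has an optimal cocharacter $\lambda$ defined over $\Q$, whose parabolic subgroup $P_\lambda$ contains the stabilizer of $w$. Replacing $(g,w)$ by $(g\gamma^{-1},\gamma w)$ with $\gamma\in G(\Q)$, we may assume that $\lambda$ belongs to a fixed finite set. Let $j>0$ be the lowest $\lambda$-weight in $w$. By \cite[Prop.~1.12]{RR}, there is a nonconstant homogeneous polynomial $f$ on $V_{\ge j}/V_{>j}$ with $f(w)\ne0$, which transforms under $P_\lambda$ by a positive multiple $\chi$ of the character dual to $\lambda$. By finite generation we can take $f$ from a fixed finite set of rational polynomials.

Write $g=kb$, with $k$ in a fixed compact set and $b\in P_\lambda(\A)$. Then
$$
|\chi(b)|_\A=|f(bw)|_\A\ll\|gw\|^{\deg f}.
$$
The character $\chi$ is a positive rational combination of the characters by which $P_\lambda$ acts on the vectors $w_P$, for the maximal parabolic $\Q$-subgroups $P\supseteq P_\lambda$. Hence one of the numbers $\|g\,w_P\|\asymp\|b\,w_P\|$ is less than $1$ if $\rho$ is small.
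\end{proof}

\begin{prop}\label{p:nondiv}
Let $H$ be split over $\Q_p$ and let $\eps>0$. There is a compact set $C\subseteq Y$ with the following property. Let $x\in U(\Q)\cap G(\Q_p)x_0$ and $g\in G(\A)$, and suppose that $\|g\,w_P\|\ge1$ for all proper parabolic $\Q$-subgroups $P\supseteq R_x$. Then the set of $u\in R_x(\A)/R_x(\Q)$ with $gu\notin C$ has invariant probability at most $\eps$.
\end{prop}

\begin{proof}
A suitable product of one-parameter unipotent subgroups gives a polynomial map $\Theta:\Q_p^k\to R_x(\Q_p)$ with Zariski dense image and $\Theta(0)=1$. Since $R_x$ is conjugate to $R$ over $\Q_p$, we can take $k$ and the degree of $\Theta$ independent of $x$.

We use the quantitative nondivergence theorem of Kleinbock and Tomanov \cite{KT}, for the $\Z[1/p]$-lattices in $\fg'$ defined by $g\Theta(t)u$. It provides constants $c_1,c_2>0$, depending only on $p$, $k$, the degree and $\dim\fg'$, such that the following holds. Let $D\subseteq\Q_p^k$ be a ball with
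\begin{equation}\label{e:kt}
\sup_{t\in D}\|g\Theta(t)u\,w\|\ge\rho
\end{equation}
for all nonzero rational decomposable $w\in\wedge\fg'$. Then for $\delta\le\rho$, the proportion of $t\in D$ such that $\|g\Theta(t)u\,w\|<\delta$ for some nonzero rational $w\in\fg'$ is at most $c_1(\delta/\rho)^{c_2}$.

Take $\rho$ from Lemma \ref{l:kempf} and fix $u\in R_x(\A)$. Only finitely many rational lines $\Q w$ have $\|guw\|<\rho$. None of these vectors is fixed by $R_x$, by Lemma \ref{l:kempf} and the hypothesis on $g$. For each of them $t\mapsto\Theta(t)u_pw$ is thus a nonconstant polynomial map, and hence unbounded. So \eqref{e:kt} holds for all large balls around $0$.

Choose $\delta$ with $c_1(\delta/\rho)^{c_2}\le\eps$. Let $C$ be the set of $g'\in Y$ with $\|g'w\|\ge\delta$ for all nonzero rational $w\in\fg'$. It is compact by Mahler's criterion. The invariant measure on $R_x(\A)/R_x(\Q)$ is preserved by each $\Theta(t)$. The probability in question is therefore the mean over $u$ of the proportion of $t\in D$ with $g\Theta(t)u\notin C$. Letting $D$ grow and applying Fatou's lemma, we find that it is at most $\eps$.
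\end{proof}

\end{document}
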